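\documentclass[12pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem*{known}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\renewcommand\thesubsection{\thesection.\Alph{subsection}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\IBr}{IBr}
\DeclareMathOperator{\Alp}{Alp}
\DeclareMathOperator{\dz}{dz}
\DeclareMathOperator{\bl}{bl}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fS}{\mathfrak S}
\newcommand{\tG}{\tilde G}
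\newcommand{\bN}{\bar N}

\begin{document}

\title{On the inductive blockwise Alperin weight condition\\ and hypoelementary groups of automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Starting from the numerical blockwise Alperin weight conjecture, recently proved by OpenAI, we show that the irreducible Brauer characters and the weights of any $\ell$-block afford isomorphic $\ell$-adic permutation lattices for its automorphism group. We deduce the inductive blockwise Alperin weight condition for every block with $\ell$-hypoelementary outer stabilizer. The condition follows for $E_8(q)$ at all primes and, up to short lists of possible exceptions, for all simple groups at the prime $2$ and for all unipotent blocks. We also prove Navarro's common generalization of the weight conjecture and the Glauberman correspondence.
\end{abstract}

\section{Introduction}

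Alperin's weight conjecture \cite{Al87} counts the modular irreducible characters of a finite group $G$ in its local subgroups. Fix a prime $\ell$. A \emph{weight} of $G$ consists of an $\ell$-subgroup $R$ and a character $\varphi$ of $N_G(R)/R$ of $\ell$-defect zero. It belongs to the $\ell$-block $B$ if the block of $N_G(R)$ containing $\varphi$ induces to $B$. We write $\Alp(B)$ for the set of $G$-classes of weights belonging to $B$, and $\IBr(B)$ for the set of irreducible Brauer characters of $B$. The conjecture was proved in a preprint of September 2026.

\begin{known}[OpenAI {\cite[Thm.~1.1]{OAI26}}]
For every finite group $G$, every prime $\ell$ and every $\ell$-block $B$ of $G$, one has $|\IBr(B)|=|\Alp(B)|$.
\end{known}

We refer to this as the \emph{numerical theorem}. All main results below depend on it, and only its statement is used.

The numerical theorem makes no assertion about automorphisms. The expected stronger statement is the \emph{inductive blockwise Alperin weight (iBAW) condition} of Sp\"ath \cite{Sp13}, which refines a condition of Navarro and Tiep \cite{NT11}. It asks for an equivariant bijection that respects Clifford theory and block induction.

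Feng, Li and Zhang \cite{FLZ20} proved the weight conjecture for special linear and unitary groups and for groups with abelian Sylow $3$-subgroups. They also verified the (iBAW) condition for certain blocks in type $\mathsf A$, among them the unipotent ones, and they completed type $\mathsf A$ in \cite{FLZ23}. The condition is further known in defining characteristic \cite{Sp13}, for alternating, Suzuki and Ree groups \cite{Ma14}, for $G_2(q)$ and ${}^3D_4(q)$ \cite{Sc16}, and for $F_4(q)$ \cite{AHL24,FYZ}. Types $\mathsf B$ and $\mathsf C$ and the sporadic groups are treated in the preprint \cite{Zh26}. For types $\mathsf D$ and $\mathsf E$ we know only of partial results, such as \cite{FLZ19,FMZ}.

Our first result holds for all finite groups. A finite group $H$ is \emph{$\ell$-hypoelementary} if $H/\mathrm O_\ell(H)$ is cyclic. Examples are the cyclic groups and the $\ell$-groups.

\begin{mainthm}\label{main:lattice}
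Let $G\unlhd\Gamma$ be finite groups and $B$ a $\Gamma$-invariant $\ell$-block of $G$. Then
\[
|\IBr(B)^H|=|\Alp(B)^H|
\]
for every $\ell$-hypoelementary subgroup $H$ of $\Gamma/G$. Consequently $\Z_\ell[\IBr(B)]$ and $\Z_\ell[\Alp(B)]$ are isomorphic $\Z_\ell[\Gamma/G]$-lattices.
\end{mainthm}

The case $H=1$ is the numerical theorem. Let $\Gamma[B]$ be Dade's ramification group \cite{Da73}, which consists of the elements of $\Gamma$ inducing an inner automorphism of the block algebra of $B$. The relation $\geqslant_b$ below is recalled in Section~\ref{sec:criterion}.

\begin{mainthm}\label{main:ibaw}
In the situation of Theorem~\ref{main:lattice}, assume that $\Gamma/\Gamma[B]$ is $\ell$-hypoelementary. Then there is a $\Gamma$-equivariant bijection $\IBr(B)\to\Alp(B)$ such that
\[
(\Gamma_\psi,G,\psi)\geqslant_b(\Gamma_{R,\varphi},N_G(R),\varphi^0)
\]
whenever $\psi$ corresponds to the class of $(R,\varphi)$. In particular, the (iBAW) condition holds for every block $B$ with $\Out(G)_B$ $\ell$-hypoelementary.
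\end{mainthm}

This gives the condition for many simple groups without any classification of their weights. As usual, $E_6^\eta(q)$ denotes $E_6(q)$ for $\eta=1$ and ${}^2E_6(q)$ for $\eta=-1$.

\begin{mainthm}\label{main:simple}
\begin{enumerate}[\rm(i)]
\item The (iBAW) condition holds at all primes for the following simple groups:
\begin{itemize}
\item $E_8(q)$, for all $q$;
\item $E_7(q)$, if $q$ is not an odd square;
\item ${}^2E_6(q)$, if $3\nmid q+1$;
\item $E_6(q)$, if $q$ is not a square and $3\nmid q-1$;
\item $\mathrm P\Omega_{2n}^-(q)$ with $n\ge4$, if $q$ is even;
\item $\mathrm P\Omega^+_{2n}(q)$ with $n\ge5$, if $q$ is even and not a square.
\end{itemize}
\item It holds at $\ell=3$ for all ${}^2E_6(q)$, and for $E_6(q)$ if $q$ is not a square.
\item It holds at $\ell=2$ for all finite non-abelian simple groups, except possibly $\mathrm P\Omega_8^+(q)$ with $q$ odd and $E_6^\eta(q)$ with $q$ odd and $3\mid q-\eta$.
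\end{enumerate}
\end{mainthm}

The next result carries the unipotent case of \cite[Thm.~2]{FLZ20} from type $\mathsf A$ to all Lie types, bad primes included.

\begin{mainthm}\label{main:unipotent}
Let $G$ be a quasi-simple group of Lie type arising from a simply connected algebraic group over $\mathbb F_q$, and let $\ell\nmid q$. The (iBAW) condition holds for every unipotent $\ell$-block of $G$, except possibly when $G=\mathrm{Spin}_8^+(q)$ and $\ell=2$, or when $G=E_6(q)_{\mathrm{sc}}$ with $q$ a square and $\ell=3$.
\end{mainthm}

Navarro \cite{Na17} proposed a statement containing both the weight conjecture and the count given by the Glauberman correspondence. Mart\'inez, Rizo and Rossi \cite[Conj.~A]{MRR} reduced it to the (iBAW) condition for simple groups. We prove it for all finite groups.

\begin{mainthm}\label{main:navarro}
Let $G\unlhd\Gamma$ with $\Gamma/G$ an $\ell$-group, and let $B$ be a $\Gamma$-invariant $\ell$-block of $G$. Then $|\IBr(B)^\Gamma|$ is the number of $\Gamma$-classes of weights $(Q,\vartheta)$ of $\Gamma$ such that $\Gamma=GQ$ and $\bl(\vartheta)^\Gamma$ covers $B$.
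\end{mainthm}

We do not obtain the (iBAW) condition for all simple groups. A permutation lattice does not determine the underlying set for a Klein four group when $\ell$ is odd, or for $\fS_3$ when $\ell=2$, and groups of this kind are responsible for the cases left open above. We also prove nothing about the Galois refinement of the conjecture studied in \cite{FFZ}.

For cyclic $\ell'$-groups $H$, Theorem~\ref{main:lattice} follows from the numerical theorem by a routine Clifford-theoretic count. Such counts only see pairs of commuting automorphisms, so they do not reach a general $\ell$-group. Our main step is Proposition~\ref{prop:local}. It expresses the fixed points of an $\ell$-group of automorphisms, on an alternating sum over chains, through the same sums for centralizers.

The tools are classical. The alternating sums and the conjugation modules attached to chains come from Kn\"orr and Robinson \cite{KR89}. The projectivity phenomenon behind Proposition~\ref{prop:local} goes back to their paper and to Webb \cite{We87}. Lemma~\ref{lem:St} is of a kind familiar from Quillen \cite{Qu78} and Bouc \cite{Bo84}. Section~\ref{sec:criterion} is an application of Dade's theory \cite{Da73}, in the spirit of Koshitani and Sp\"ath \cite{KS15}.

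\vspace{2ex}
Section~\ref{sec:criterion} gives a cohomological criterion for block isomorphisms, and Section~\ref{sec:chains} establishes the local formula. Theorems~\ref{main:lattice}, \ref{main:ibaw} and \ref{main:navarro} are proved in Section~\ref{sec:fixed}. Theorems~\ref{main:simple} and \ref{main:unipotent} are proved in Section~\ref{sec:Lie}.

\section{A criterion for block isomorphisms}\label{sec:criterion}

Groups are finite, and the notation for characters and blocks is that of \cite{Na98}. We fix a large enough $\ell$-modular system $(K,\cO,k)$ with $k=\overline{\mathbb F}_\ell$. A block $B$ of $G$ has idempotent $e_B\in Z(kG)$ and central character $\omega_B$. For $z\in kG$ and $L\le G$, the element $z|_L\in kL$ is obtained by deleting the terms outside $L$. The Brauer homomorphism is $\Br_Q(z)=z|_{C_G(Q)}$. Subscripts denote stabilizers, superscripts denote fixed points, and $\chi^0$ is the restriction of $\chi$ to $\ell$-regular elements.

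Let $G\unlhd\Gamma$ and let $B$ be a $\Gamma$-invariant block of $G$. Let $\psi\in\IBr(B)$ and let $(R,\varphi)$ be a weight belonging to $B$. Put $N=N_G(R)$ and $H=\Gamma_{R,\varphi}$, and assume that $\Gamma_\psi=GH$. Then $H=N_{\Gamma_\psi}(R)$, and we identify $A:=\Gamma_\psi/G$ with $H/N$. Every defect group $P$ of $\bl(\varphi)$ contains $R$, so $C_{\Gamma_\psi}(P)\le H$.

In this situation the \emph{block isomorphism of modular character triples}
\begin{equation}\label{eq:geqb}
(\Gamma_\psi,G,\psi)\geqslant_b(H,N,\varphi^0)
\end{equation}
means the following; see \cite[\S3]{Sp17} or \cite[\S2]{FFZ}. There are projective $k$-representations $\cP$ of $\Gamma_\psi$ and $\cP'$ of $H$, associated with $\psi$ and $\varphi^0$, such that
\begin{enumerate}[(a)]
\item $\cP$ and $\cP'$ have the same factor set on $A$;
\item for each sum $z$ of an orbit of $G$ acting on $\Gamma_\psi$ by conjugation, the scalar matrices $\cP(z)$ and $\cP'(z|_H)$ have the same scalar.
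\end{enumerate}
The usual requirement on $C_{\Gamma_\psi}(G)$ is the case of orbits of length one in (b).

By \cite[Thm.~4.4]{Sp17}, the (iBAW) condition for $B$ amounts to the existence of an equivariant bijection $\IBr(B)\to\Alp(B)$ satisfying \eqref{eq:geqb} for $\Gamma=G\rtimes\Aut(G)_B$. A simple group satisfies the condition at $\ell$ if all blocks of its universal $\ell'$-covering group do.

Let $\Gamma[B]$ be the group of $x\in\Gamma$ that act on $kGe_B$ as an inner automorphism. It is normal in $\Gamma$, contains $GC_\Gamma(G)$, and fixes every element of $\IBr(B)$.

\begin{thm}\label{thm:criterion}
Keep the above notation, and let $\alpha,\alpha'$ be the factor sets of any projective representations $\cP,\cP'$ associated with $\psi,\varphi^0$. There is a class
\[
o(\psi,\varphi)\in H^2(\Gamma_\psi/\Gamma[B],k^\times)
\]
that inflates to the class of $\alpha/\alpha'$ on $A$, and whose vanishing implies \eqref{eq:geqb}.
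\end{thm}

\begin{proof}
Let $\cC=\bigoplus_{a\in A}\cC_a$ be the centralizer of $G$ in $k\Gamma_\psi e_B$, graded by the cosets of $G$. The component $\cC_1=Z(kG)e_B$ is local. The component $\cC_a$ contains a unit of $\cC$ if and only if $a$ lies in $U:=\Gamma[B]/G$.

For homogeneous $z\in\cC$, let $\omega(z)$ and $\omega'(z)$ be the scalars of $\cP(z)$ and $\cP'(z|_H)$. The map $\cP'$ is constant on cosets of $R$, so non-trivial $R$-orbits contribute nothing to $\cP'(z|_H)$. Hence $\cP'(z|_H)=\cP'(\Br_R(z))$. As $\Br_R$ is multiplicative, we get for $y\in\cC_a$ and $z\in\cC_b$
\begin{equation}\label{eq:omega}
\omega(y)\omega(z)=\alpha(a,b)\omega(yz),\qquad
\omega'(y)\omega'(z)=\alpha'(a,b)\omega'(yz).
\end{equation}
Both $\omega$ and $\omega'$ equal $\omega_B$ on $\cC_1$, because $\bl(\varphi)^G=B$. Some power of a homogeneous element lies in $\cC_1$. So \eqref{eq:omega} shows that $\omega$ and $\omega'$ are non-zero on homogeneous units and vanish on homogeneous non-units.

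For $a\in U$ put $\rho(a)=\omega'(z)/\omega(z)$, where $z\in\cC_a$ is a unit. Two such units differ by a factor in $\cC_1$, so $\rho(a)$ is well defined.

Put $\beta=\alpha/\alpha'$. Let $E=k^\times\times A$ be the central extension with product $(\lambda,a)(\mu,b)=(\lambda\mu\beta(a,b),ab)$. By \eqref{eq:omega},
\[
U'=\{(\rho(a),a)\mid a\in U\}
\]
is a subgroup of $E$. We claim that it is normal. Let $h\in H$ have image $t\in A$, and let $z\in\cC_a$ be a unit. Put $z'=hzh^{-1}$ and $a'=tat^{-1}$. Applying $\cP$ to $hz=z'h$ gives $\omega(z)/\alpha(t,a)=\omega(z')/\alpha(a',t)$. Applying $\cP'$ to $h\Br_R(z)=\Br_R(z')h$ gives the same equation for $\omega'$ and $\alpha'$. Therefore $\rho(a)\beta(t,a)=\rho(a')\beta(a',t)$, that is,
\[
(1,t)(\rho(a),a)=(\rho(a'),a')(1,t).
\]
This proves the claim.

Let $o(\psi,\varphi)$ be the class of the central extension $E/U'$ of $A/U$ by $k^\times$. It inflates to the class of $\beta$. If it vanishes, then $\rho$ extends to a function on $A$ such that $a\mapsto(\rho(a),a)$ is a homomorphism $A\to E$. Then $\rho\cP$ has factor set $\alpha/\beta=\alpha'$, and its scalars agree with $\omega'$ on all homogeneous elements of $\cC$. Replacing an orbit sum $z$ by $ze_B$ changes neither scalar in (b). So $\rho\cP$ and $\cP'$ satisfy (a) and (b).
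\end{proof}

Subgroups and quotients of $\ell$-hypoelementary groups are $\ell$-hypoelementary. We need two more properties.

\begin{lem}\label{lem:hypo}
Let $H$ be $\ell$-hypoelementary.
\begin{enumerate}[\rm(i)]
\item $H^2(H,k^\times)=1$.
\item If $\pi:L\to H$ is a surjective homomorphism, then $H$ is the image of an $\ell$-hypoelementary subgroup of $L$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), restrict to Sylow subgroups. Those for primes other than $\ell$ are cyclic and $k^\times$ is divisible. For the prime $\ell$, use that $k^\times$ is uniquely $\ell$-divisible.

For (ii), let $P$ be a Sylow $\ell$-subgroup of $\pi^{-1}(\mathrm O_\ell(H))$. By the Frattini argument some $x\in N_L(P)$ maps to a generator of $H/\mathrm O_\ell(H)$. Take $P\langle x\rangle$.
\end{proof}

\section{Chains of $\ell$-subgroups and permutation modules}\label{sec:chains}

A \emph{datum} is a triple $(\Gamma,G,e)$, where $G\unlhd\Gamma$ and $e$ is a $\Gamma$-invariant central idempotent of $kG$, possibly zero. We fix one for this section. We write $\IBr(G,e)$, $\dz(G,e)$ and $\Alp(G,e)$ for the irreducible Brauer characters, the defect zero characters and the classes of weights of the blocks occurring in $e$. All three are $\Gamma/G$-sets.

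\subsection{Basic results}

There are two ways of passing to a local datum.
\begin{itemize}
\item An $\ell$-subgroup $Q\le\Gamma$ gives $(N_\Gamma(Q),C_G(Q),\Br_Q(e))$.
\item An $\ell$-subgroup $R\le G$ gives $(N_\Gamma(R)/R,\bN_R,\bar e_R)$. Here $\bN_R=N_G(R)/R$, and $\bar e_R$ is the image of $\Br_R(e)$ in $k\bN_R$.
\end{itemize}
Let $\fB(L)$ be the Burnside ring of a group $L$. Its elements are determined by their \emph{marks}, that is, their numbers of fixed points under the subgroups of $L$. The description of block induction by the Brauer homomorphism \cite[Thm.~4.14]{Na98} gives
\begin{equation}\label{eq:Alp}
\Alp(G,e)=\sum_R\Ind\dz(\bN_R,\bar e_R)\quad\text{in }\fB(\Gamma/G).
\end{equation}
Here $R$ runs over the $\Gamma$-classes of $\ell$-subgroups of $G$, including $R=1$. Induction is from $N_\Gamma(R)/N_G(R)$, viewed as a subgroup of $\Gamma/G$.

For $L\le G$, the element $e|_L$ is central in $kL$ and has coefficients in a finite field. So exactly one idempotent occurs among its positive powers. We call this idempotent $e_L$. Note that $e_G=e$.

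\begin{lem}\label{lem:idem}
Let $L\le G$.
\begin{enumerate}[\rm(i)]
\item If an $\ell$-subgroup $Q\le\Gamma$ normalizes $L$, then $\Br_Q(e_L)=(\Br_Q(e))_{C_L(Q)}$.
\item If $R$ is a normal $\ell$-subgroup of $L$, then $\IBr(L,e_L)=\IBr(L/R,(\bar e_R)_{L/R})$.
\end{enumerate}
\end{lem}

\begin{proof}
The ring homomorphism $\Br_Q:(kL)^Q\to kC_L(Q)$ sends $e|_L$ to $\Br_Q(e)|_{C_L(Q)}$. Taking powers gives (i).

The homomorphism $kL\to k[L/R]$ kills the sums of non-trivial $R$-conjugation orbits. So it sends $e|_L$ to $\bar e_R|_{L/R}$, and hence $e_L$ to $(\bar e_R)_{L/R}$. Since $R$ acts trivially on simple $kL$-modules, (ii) follows.
\end{proof}

Let $\cS(G)$ be the poset of non-trivial $\ell$-subgroups of $G$. Define
\[
\St_G=\sum_{n\ge0}(-1)^n\,[\{\text{chains }P_1<\dots<P_n\text{ in }\cS(G)\}]\in\fB(\Gamma),
\]
where the term $n=0$ is the empty chain. The mark of $\St_G$ at $H\le\Gamma$ is $1-\chi(\cS(G)^H)$, with $\chi$ the Euler characteristic. We use the fact that comparable order-preserving maps of posets are homotopic \cite[1.3]{Qu78}.

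\begin{lem}\label{lem:St}
\begin{enumerate}[\rm(i)]
\item Let $Q\le\Gamma$ be an $\ell$-subgroup. Then $(\St_G)^Q=\St_{C_G(Q)}$ in $\fB(N_\Gamma(Q))$. This element is zero if $Q\cap G\ne1$.
\item In $\fB(\Gamma)$ one has $1=\sum_R\Ind_{N_\Gamma(R)}^\Gamma\St_{\bN_R}$, with $R$ as in \eqref{eq:Alp}.
\end{enumerate}
\end{lem}

\begin{proof}
We compare marks.

(i) Let $H\le N_\Gamma(Q)$. The map $P\mapsto C_P(Q)$ retracts $\cS(G)^{HQ}$ onto $\cS(C_G(Q))^H$, and $C_P(Q)\le P$. So the two posets are homotopy equivalent. If $Q_0=Q\cap G$ is non-trivial, then $P\le PQ_0\ge Q_0$ contracts $\cS(G)^{HQ}$.

(ii) Let $H\le\Gamma$, and let $\mathcal T$ be the poset of all $H$-invariant $\ell$-subgroups of $G$. It has a least element, so $\chi(\mathcal T)=1$. Sorting non-empty chains by their least term gives
\[
1=\sum_{R\in\mathcal T}\bigl(1-\chi(\mathcal T_{>R})\bigr).
\]
The map $P\mapsto N_P(R)/R$ is a homotopy equivalence from $\mathcal T_{>R}$ to $\cS(\bN_R)^H$. So the sum is the mark at $H$ of the right-hand side of (ii).
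\end{proof}

\subsection{Conjugation modules}

An \emph{$\ell$-permutation module} is a direct summand of a permutation module over $k$. Identities between such modules are taken in the Green ring. For a finite $\Gamma$-set $X$ put
\begin{align*}
I_{G,e}(X)&=\{(x,\psi)\mid x\in X,\ \psi\in\IBr(G_x,e_{G_x})\}/G,\\
W_{G,e}(X)&=\bigoplus_{x\in X}kG_x\,e_{G_x}.
\end{align*}
The first is a $\Gamma/G$-set. The second is a $k\Gamma$-module under conjugation. It is a summand of the permutation module on $\{(x,g)\mid g\in G_x\}$. Both constructions are additive in $X$, so they extend to $\fB(\Gamma)$. We abbreviate
\[
I(G,e)=I_{G,e}(\St_G),\qquad W(G,e)=W_{G,e}(\St_G).
\]
For a $k\Gamma$-module $V$, we write $V_G$ for the $k[\Gamma/G]$-module of $G$-coinvariants.

\begin{lem}\label{lem:coinv}
One has $W(G,e)_G=k[I(G,e)]$.
\end{lem}

\begin{proof}
Let $L$ be a finite group and $f$ a central idempotent of $kL$. Take an $\ell$-element $u\in L$ and $\psi\in\IBr(C_L(u))$. Let $\theta_{u,\psi}$ be the class function on $L$ that vanishes off the $\ell$-section of $u$ and satisfies $\theta_{u,\psi}(uy)=\psi(y)$ for $\ell$-regular $y\in C_L(u)$.

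Brauer character tables are invertible over $\cO$. Hence the $\theta_{u,\psi}$, for $(u,\psi)$ up to $L$-conjugacy, form a basis of the $\cO$-valued class functions on $L$. By Brauer's second main theorem \cite[Thm.~5.2]{Na98}, the characters of a block $b$ lie in the span of those $\theta_{u,\psi}$ with $\bl(\psi)^L=b$. So this basis is compatible with the block decomposition.

Reduce modulo the maximal ideal of $\cO$. We obtain a basis of the dual of $(kLf)_L$, indexed by the $L$-classes of pairs $(u,\psi)$ with $\psi\in\IBr(C_L(u),\Br_{\langle u\rangle}(f))$. Group isomorphisms respect these bases.

Apply this to each $(L,f)=(G_x,e_{G_x})$ and use Lemma~\ref{lem:idem}(i). Since permutation modules are self-dual, we find
\[
W_{G,e}(X)_G\cong\bigoplus_u\Ind k\bigl[I_{C_G(u),\Br_{\langle u\rangle}(e)}(X^{\langle u\rangle})\bigr].
\]
Here $u$ runs over the $\Gamma$-classes of $\ell$-elements of $G$, and induction is from $C_\Gamma(u)/C_G(u)$ to $\Gamma/G$. Both sides are additive in $X$. For $X=\St_G$, the terms with $u\ne1$ vanish by Lemma~\ref{lem:St}(i).
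\end{proof}

For an $\ell$-subgroup $Q$, the Brauer construction $V(Q)$ is the quotient of $V^Q$ by the relative traces from proper subgroups of $Q$. We use the following facts from \cite{Br85}.
\begin{itemize}
\item For a permutation module, $k[Y](Q)=k[Y^Q]$.
\item An indecomposable $\ell$-permutation module $V$ has $V(Q)\ne0$ if and only if $Q$ lies in a vertex of $V$.
\item On the indecomposable $\ell$-permutation modules with vertex $Q$, the map $V\mapsto V(Q)$ is injective on isomorphism classes and has indecomposable values.
\end{itemize}

\begin{lem}\label{lem:Brauer}
For every $\ell$-subgroup $Q\le\Gamma$ one has
\[
W(G,e)(Q)=W(C_G(Q),\Br_Q(e)).
\]
Moreover, $W(G,e)$ is a $\Z$-linear combination of indecomposable $\ell$-permutation modules whose vertices meet $G$ trivially.
\end{lem}

\begin{proof}
For a $\Gamma$-set $X$, Lemma~\ref{lem:idem}(i) gives
\[
W_{G,e}(X)(Q)=\bigoplus_{x\in X^Q}kC_{G_x}(Q)\Br_Q(e_{G_x})=W_{C_G(Q),\Br_Q(e)}(X^Q).
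\]
With Lemma~\ref{lem:St}(i), this proves the formula and shows that $W(G,e)(Q)=0$ whenever $Q\cap G\neq1$.

Suppose that some indecomposable module with non-zero coefficient in $W(G,e)$ has a vertex $Q$ with $Q\cap G\ne1$. Choose it with $|Q|$ maximal. Then the only modules contributing to $W(G,e)(Q)$ are those with vertex $Q$, and their Brauer constructions are linearly independent. This contradicts $W(G,e)(Q)=0$.
\end{proof}

\subsection{A local formula}

Now let $G\le M\unlhd\Gamma$ with $M/G$ an $\ell$-group. Let $\mathcal Q$ be the set of complements to $G$ in $M$, which may be empty. For $Q\in\mathcal Q$ we have $N_M(Q)=Q\times C_G(Q)$. In this subsection $\Ind$ denotes induction from $N_\Gamma(Q)/N_M(Q)$ to $\Gamma/M$.

\begin{lem}\label{lem:complements}
Let $V$ be an $\ell$-permutation $k\Gamma$-module such that the vertices of its indecomposable summands meet $G$ trivially. Then
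\[
(V_G)(M/G)\cong\bigoplus_{Q\in\mathcal Q/\Gamma}\Ind\bigl(V(Q)_{C_G(Q)}\bigr).
\]
\end{lem}

\begin{proof}
Let $Q\in\mathcal Q$. As $Q\cong M/G$, the map $V^Q\to(V_G)^{M/G}$ sends relative traces from proper subgroups to such traces. Summing over $Q$ gives a homomorphism of $k[\Gamma/M]$-modules
\[
\Bigl(\bigoplus_{Q\in\mathcal Q}V(Q)\Bigr)_G\longrightarrow(V_G)(M/G),
\]
which is natural in $V$. Its source is the right-hand side of the assertion.

By hypothesis, $V$ is a summand of $k[Y]$ for a $\Gamma$-set $Y$ on which $G$ acts freely. By naturality we may assume that $V=k[Y]$. The source then has as a basis the $G$-orbits of pairs $(Q,y)$ with $y\in Y^Q$. The target has as a basis the $M$-stable $G$-orbits on $Y$. The orbit of $y$ is $M$-stable if and only if $M_y\in\mathcal Q$, and in that case $M_y$ is the only member of $\mathcal Q$ fixing $y$. So the map is a bijection between the two bases.
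\end{proof}

The next lemma is the counting form of the Dade--Glauberman--Nagao correspondence. We include the short proof.

\begin{lem}\label{lem:DGN}
There is an isomorphism of $\Gamma/M$-sets
\[
\dz(G,e)^M\cong\coprod_{Q\in\mathcal Q/\Gamma}\Ind\dz(C_G(Q),\Br_Q(e)).
\]
\end{lem}

\begin{proof}
We use \cite[9.6, 9.14 and 9.17]{Na98}. If $b$ is an $M$-invariant block of $G$, then $e_b$ is a block idempotent of $kM$. A defect group $Q$ of that block of $M$ satisfies $M=GQ$, and $Q\cap G$ is a defect group of $b$. Conversely, a block of $M$ with a defect group supplementing $G$ covers an $M$-invariant block. Hence $\dz(G,1)^M$ is in bijection with the blocks of $M$ having a defect group in $\mathcal Q$.

By Brauer's first main theorem, the blocks of $M$ with defect group $Q\in\mathcal Q$ correspond under $\Br_Q$ to the blocks of $Q\times C_G(Q)$ with defect group $Q$. These are the defect zero blocks of $C_G(Q)$. All these bijections are $\Gamma$-equivariant. Since $\Br_Q$ is multiplicative, the blocks occurring in $e$ go to those occurring in $\Br_Q(e)$.
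\end{proof}

We now define
\[
\varepsilon(G,e)=I(G,e)-\dz(G,e)\in\fB(\Gamma/G).
\]

\begin{prop}\label{prop:local}
In the Green ring of $k[\Gamma/M]$ one has
\[
k\bigl[\varepsilon(G,e)^{M/G}\bigr]=\sum_{Q\in\mathcal Q/\Gamma}\Ind k\bigl[\varepsilon(C_G(Q),\Br_Q(e))\bigr].
\]
\end{prop}

\begin{proof}
The right-hand side makes sense because $Q$ acts trivially on $C_G(Q)$. Apply in turn Lemma~\ref{lem:coinv}, Lemmas~\ref{lem:Brauer} and \ref{lem:complements}, and Lemma~\ref{lem:coinv} for the local data. This gives
\begin{align*}
k\bigl[I(G,e)^{M/G}\bigr]
&=\bigl(W(G,e)_G\bigr)(M/G)\\
&=\sum_{Q\in\mathcal Q/\Gamma}\Ind\bigl(W(C_G(Q),\Br_Q(e))_{C_G(Q)}\bigr)\\
&=\sum_{Q\in\mathcal Q/\Gamma}\Ind k\bigl[I(C_G(Q),\Br_Q(e))\bigr].
\end{align*}
Now subtract the identity of Lemma~\ref{lem:DGN}.
\end{proof}

\section{Fixed points on Brauer characters and weights}\label{sec:fixed}

For a datum $(\Gamma,G,e)$ put
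\[
\delta(G,e)=\IBr(G,e)-\Alp(G,e)\in\fB(\Gamma/G).
\]
Apply $I_{G,e}$ to Lemma~\ref{lem:St}(ii). The left-hand side becomes $\IBr(G,e)$. By Lemma~\ref{lem:idem}(ii), the term indexed by $R$ becomes $\Ind I(\bN_R,\bar e_R)$. Subtracting \eqref{eq:Alp}, we obtain an equivariant form of the Kn\"orr--Robinson identity:
\begin{equation}\label{eq:KR}
\delta(G,e)=\varepsilon(G,e)+\sum_{R\ne1}\Ind\varepsilon(\bN_R,\bar e_R).
\end{equation}

Two observations will be used repeatedly. The mark of an induced set at a subgroup $H$ is a sum of marks at conjugates of $H$. Also, $\delta$ and $\varepsilon$ are compatible with replacing $\Gamma$ by a subgroup containing $G$.

The numerical theorem enters only in the following lemma.

\begin{lem}\label{lem:cyclic}
For every datum, the marks of $\delta(G,e)$ and of $\varepsilon(G,e)$ vanish at all cyclic $\ell'$-subgroups of $\Gamma/G$.
\end{lem}

\begin{proof}
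We treat $\delta$ first. We may assume that $A=\Gamma/G$ is a cyclic $\ell'$-group, and we argue by induction on $|A|$. Note that $e$ is a central idempotent of $k\Gamma$.

By Clifford theory for cyclic quotients \cite[Ch.~8]{Na98}, exactly $|A_\psi|$ irreducible Brauer characters of $\Gamma$ lie over the orbit of $\psi\in\IBr(G,e)$.

Every $\ell$-subgroup $R$ of $\Gamma$ lies in $G$, and $N_\Gamma(R)/N_G(R)$ is a cyclic $\ell'$-group. So $\dz(N_\Gamma(R)/R,\bar e_R)$ consists of all irreducible characters lying over $\dz(\bN_R,\bar e_R)$. Hence exactly $|A_w|$ classes of weights of $\Gamma$ lie over the orbit of $w\in\Alp(G,e)$.

For any finite $A$-set $Y$, summing $|A_y|$ over orbit representatives gives
\[
\frac1{|A|}\sum_{y\in Y}|A_y|^2=\frac1{|A|}\sum_{a,b\in A}|Y^{\langle a,b\rangle}|.
\]
The numerical theorem for $\Gamma$ therefore says that the marks of $\delta(G,e)$ at the subgroups $\langle a,b\rangle$, for $(a,b)\in A^2$, add up to zero. The marks at proper subgroups vanish by induction. So the mark at $A$ vanishes too.

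The assertion for $\varepsilon$ follows from \eqref{eq:KR} by induction on $|G|$, since $|\bN_R|<|G|$ for $R\ne1$.
\end{proof}

\begin{thm}\label{thm:marks}
For every datum, the marks of $\varepsilon(G,e)$ and of $\delta(G,e)$ vanish at all $\ell$-hypoelementary subgroups of $\Gamma/G$.
\end{thm}

\begin{proof}
By \eqref{eq:KR} it is enough to treat $\varepsilon$. We may assume that $\Gamma/G$ is $\ell$-hypoelementary, and we compute the mark at $\Gamma/G$. Let $M/G=\mathrm O_\ell(\Gamma/G)$, and let $a$ generate the cyclic $\ell'$-group $\Gamma/M$.

Evaluate the Brauer characters of the two sides of Proposition~\ref{prop:local} at $a$. On the left we get the mark of $\varepsilon(G,e)$ at $\Gamma/G$. On the right we get a linear combination of marks of the elements $\varepsilon(C_G(Q),\Br_Q(e))$ at cyclic subgroups of $N_\Gamma(Q)/QC_G(Q)$. These are $\ell'$-groups, so they are images of cyclic $\ell'$-subgroups of $N_\Gamma(Q)/C_G(Q)$. All these marks vanish by Lemma~\ref{lem:cyclic}.
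\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:lattice}]
The first assertion is Theorem~\ref{thm:marks} for $e=e_B$. The second follows from Conlon's theorem \cite{Co68}. It states that two finite sets acted on by a finite group afford isomorphic lattices over $\Z_\ell$ if and only if their marks agree at all $\ell$-hypoelementary subgroups.
\end{proof}

An element of $\Gamma$ that fixes $\IBr(B)$ pointwise also fixes $\Alp(B)$ pointwise, by Theorem~\ref{main:lattice} for the cyclic group it generates. In particular, $\Gamma[B]$ acts trivially on both sets.

\begin{proof}[Proof of Theorem~\ref{main:ibaw}]
Both $\IBr(B)$ and $\Alp(B)$ are $\Gamma/\Gamma[B]$-sets. By Lemma~\ref{lem:hypo}(ii), every subgroup of $\Gamma/\Gamma[B]$ is the image of an $\ell$-hypoelementary subgroup of $\Gamma/G$. So by Theorem~\ref{main:lattice} the two sets have the same marks, and there is a $\Gamma$-equivariant bijection between them.

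If $\psi$ corresponds to the class of $(R,\varphi)$, then $\Gamma_\psi=G\Gamma_{R,\varphi}$. The class $o(\psi,\varphi)$ is trivial by Lemma~\ref{lem:hypo}(i). So Theorem~\ref{thm:criterion} gives \eqref{eq:geqb}.

For the last assertion take $\Gamma=G\rtimes\Aut(G)_B$. Then $\Gamma/\Gamma[B]$ is a quotient of $\Out(G)_B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:navarro}]
Put $e=e_B$. This is also the idempotent of the unique block of $\Gamma$ covering $B$. By Theorem~\ref{main:lattice} and \eqref{eq:Alp},
\[
|\IBr(B)^\Gamma|=|\Alp(B)^\Gamma|=\sum_R\bigl|\dz(\bN_R,\bar e_R)^{N_\Gamma(R)}\bigr|,
\]
where $R$ runs over the $\Gamma$-classes of $\ell$-subgroups of $G$ with $\Gamma=GN_\Gamma(R)$.

Apply Lemma~\ref{lem:DGN} to $\bN_R\unlhd N_\Gamma(R)/R$. The complements to $\bN_R$ are the groups $Q/R$, where $Q$ is an $\ell$-subgroup with $Q\cap G=R$ and $\Gamma=GQ$. For such $Q$ we have $N_\Gamma(Q)\le N_\Gamma(R)$, and hence
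\[
C_{\bN_R}(Q/R)\cong N_\Gamma(Q)/Q.
\]

It remains to identify the idempotents. The element $\Br_R(e)-\Br_Q(e)$ is a linear combination of sums of non-trivial $Q$-orbits on $C_G(R)$. In $k\bN_R$ these sums become relative traces from proper subgroups of $Q/R$, so $\Br_{Q/R}$ kills them. Thus $\Br_{Q/R}(\bar e_R)$ is the image of $\Br_Q(e)$ in $k[N_\Gamma(Q)/Q]$. The defect zero characters $\vartheta$ belonging to this idempotent are exactly those for which $\bl(\vartheta)^\Gamma$ covers $B$. Summing over $R$ and $Q$ completes the proof.
\end{proof}

\section{The inductive condition for groups of Lie type}\label{sec:Lie}

Let $S$ be a simple group of Lie type over $\mathbb F_q$, where $q=p^f$. We recall from \cite[Thms.~2.5.1 and 2.5.12]{GLS98} that $\Out(S)=\Delta\rtimes D$. Here $\Delta$ is the abelian group of diagonal automorphisms, and $D\le\Aut(S)$ is generated by field and graph automorphisms.

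The group $D$ is cyclic except possibly for the untwisted types $\mathsf A_n$ with $n\ge2$, $\mathsf D_n$ and $\mathsf E_6$. In those types
\[
D=\langle F_p\rangle\times X,
\]
where $F_p$ has order $f$, and $X\cong\fS_3$ for $\mathsf D_4$ while $|X|=2$ otherwise.

The order of $\Delta$ is $\gcd(2,q-1)$ for $E_7(q)$ and $\gcd(3,q-\eta)$ for $E_6^\eta(q)$. In all remaining types other than $\mathsf A$ it is a power of $2$. It is $1$ for $E_8(q)$ and for orthogonal groups with $q$ even.

\begin{proof}[Proof of Theorem~\ref{main:simple}]
The outer automorphism group of the universal $\ell'$-covering group of $S$ embeds in $\Out(S)$. So by Theorem~\ref{main:ibaw} it suffices that $\Out(S)$ be $\ell$-hypoelementary.

In (i) the group $\Out(S)$ is cyclic. For $E_7(q)$ this uses $\Out(S)=\Delta\times D$. In (ii), $\Delta$ is a $3$-group and $D$ is cyclic.

In (iii), type $\mathsf A$ is covered by \cite{FLZ23} and characteristic $2$ by \cite[Thm.~C]{Sp13}. For alternating and sporadic groups, $\Out(S)$ is a $2$-group. For the remaining groups that are not excluded, $\Delta$ is a $2$-group and $D$ is abelian with cyclic odd part. Thus $\Out(S)$ is $2$-hypoelementary.
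\end{proof}

From now on $G$ is as in Theorem~\ref{main:unipotent} and $B$ is a unipotent $\ell$-block of $G$. We have $\Out(G)=\Delta\rtimes D$ as above. Put $\Gamma=G\rtimes\Aut(G)_B$.

\begin{lem}\label{lem:diagonal}
The $\ell'$-elements of $\Delta$ stabilize $B$ and induce inner automorphisms of $kGe_B$.
\end{lem}

\begin{proof}
We may assume that $\Delta\neq1$. Let $G\unlhd\tG$ come from a regular embedding, so that $\tG/G$ is abelian and $\tG$ induces $\Delta$ on $G$. Let $J/G$ be the Hall $\ell'$-subgroup of $\tG/G$.

Let $e$ be the idempotent of a unipotent block of $\tG$ covering $B$. It is supported on $\ell$-regular elements, so it lies in $kJ$. The group $\Lambda=\Hom(\tG/G,k^\times)\cong\Hom(J/G,k^\times)$ acts on $k\tG$ by $g\mapsto\lambda(g)g$.

The elements of $\Lambda$ correspond to central $\ell'$-elements $z$ of the dual group. Multiplication by the linear character $\hat z$ maps the union of blocks $\cE_\ell(\tG,1)$ to $\cE_\ell(\tG,z)$; see \cite[(8.19), (8.20) and Thm.~9.12]{CE04}. Hence the idempotents $\lambda\cdot e$, for $\lambda\in\Lambda$, are pairwise orthogonal.

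For $a\in J/G$ put
\[
u_a=\sum_{\lambda\in\Lambda}\lambda(a)^{-1}(\lambda\cdot e).
\]
This element is central in $k\tG$ and supported on the coset $a$, and $u_au_b=u_{ab}$. In particular $u_1$ is a central idempotent of $kG$. From $u_1e=e$ and $ee_B\ne0$ we get $u_1e_B=e_B$.

For $x$ in the coset $a$, the element $xu_{a^{-1}}$ is a unit of $kGu_1$ that acts on $kGu_1$ by conjugation as $x$ does. The assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:unipotent}]
By Lemma~\ref{lem:diagonal}, $\Gamma/\Gamma[B]$ is a section of $\Delta_\ell\rtimes D$. If $D$ is $\ell$-hypoelementary, then so is this group, and Theorem~\ref{main:ibaw} applies. Type $\mathsf A$ is \cite[Thm.~2]{FLZ20}.

Apart from the excluded cases, this leaves untwisted type $\mathsf D_n$ with $\ell\ge3$ and untwisted type $\mathsf E_6$ with $\ell\ge5$. In these cases $\ell$ is odd and good, and it divides neither $|\Delta|$ nor the order of the centre of the algebraic group. In particular $D_B$ maps onto $\Gamma/\Gamma[B]$.

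Let $\cE$ be the set of unipotent characters in $B$. We use two known results.
\begin{itemize}
\item The set $\{\chi^0\mid\chi\in\cE\}$ is a $\Z$-basis of $\Z[\IBr(B)]$ \cite[Thm.~A]{Ge93}.
\item The automorphism $F_p$ fixes every unipotent character, and in type $\mathsf D_4$ the $X$-orbits on unipotent characters have length $1$ or $3$. Each unipotent character $\chi$ extends to $G\rtimes D_\chi$ \cite[Thms.~2.4 and 2.5]{Ma08}.
\end{itemize}
Thus $D_B=\langle F_p\rangle\times X_B$, where $X_B$ has order at most $2$ or is $\fS_3$.

\smallskip
\emph{Step 1: an equivariant bijection.}
By the basis property and Theorem~\ref{main:lattice}, the $D_B$-sets $\cE$, $\IBr(B)$ and $\Alp(B)$ have the same permutation character. So $F_p$ acts trivially on all three. If $|X_B|\le2$, it follows that they are isomorphic.

Suppose that $X_B=\fS_3$, and let $t$ and $c$ be elements of orders $2$ and $3$. For any $\fS_3$-set $Y$, the number
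\[
|Y|-3|Y^t|+2|Y^c|
\]
is six times the number of orbits of length $2$ or $6$. It vanishes for $\cE$, and hence for all three sets. So all orbits have length $1$ or $3$, and their numbers are determined by the permutation character.

In either case we obtain a $D_B$-equivariant bijection $\IBr(B)\to\Alp(B)$. It is $\Gamma$-equivariant because $\Gamma[B]$ acts trivially. Each stabilizer $X_\psi$ has order at most $2$ or is $\fS_3$.

\smallskip
\emph{Step 2: extensions.}
Let $C$ be the Sylow $2$-subgroup of $\langle F_p\rangle$ and put $G_1=G\rtimes C$. Let $t\in X_B$ be an involution, if there is one. Let $\cE_1$ be the set of extensions to $G_1$ of the characters in $\cE$.

Since $C$ is a cyclic $\ell'$-group acting trivially on the three sets of Step~1, its character group $\hat C$ acts freely on
\[
\cE_1,\qquad\IBr(G_1,e_B),\qquad\Alp(G_1,e_B),
\]
with quotients $\cE$, $\IBr(B)$ and $\Alp(B)$. The action of $\hat C$ commutes with $t$. Write $Y_1\to Y$ for any of these three quotient maps. Then $|Y_1^t|\le|C|\,|Y^t|$. Equality holds if and only if all the extensions of all elements of $Y^t$ are $t$-invariant. This is the case for $Y=\cE$, by the extension result quoted above.

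The decomposition map $\Z_2[\cE_1]\to\Z_2[\IBr(G_1,e_B)]$ is a homomorphism of free modules of equal rank over the local ring $\Z_2[\hat C]$. On $\hat C$-coinvariants it is an isomorphism, by the basis property. So it is an isomorphism by Nakayama's lemma. Taking the trace of $t$, and then applying Theorem~\ref{thm:marks} to $(G_1\langle t\rangle,G_1,e_B)$, we obtain
\[
|\cE_1^t|=|\IBr(G_1,e_B)^t|=|\Alp(G_1,e_B)^t|.
\]
Hence equality holds for all three sets. It follows that every $t$-invariant $\psi\in\IBr(B)$ extends to $G_1\langle t\rangle$. Likewise, if the class of $(R,\varphi)$ is $t$-invariant, then $\varphi$ extends to $(G_1\langle t\rangle)_{R,\varphi}$.

\smallskip
\emph{Step 3: the obstruction.}
Let $\psi$ correspond to the class of $(R,\varphi)$ in Step~1, and let $\alpha,\alpha'$ be as in Theorem~\ref{thm:criterion}. We have $D_\psi=\langle F_p\rangle\times X_\psi$.

By the K\"unneth formula, $H^2(D_\psi,k^\times)$ is a $2$-group. A Sylow $2$-subgroup of $D_\psi$ is either the cyclic group $C$ or a group $C\times\langle t\rangle$ as in Step~2. So $\alpha$ and $\alpha'$ are cohomologically trivial on $D_\psi$.

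Put $U=D_\psi\cap\Gamma[B]$, so that $D_\psi/U\cong\Gamma_\psi/\Gamma[B]$. We have shown that $o(\psi,\varphi)$ inflates to the trivial class on $D_\psi$.

The commutator subgroup $[D_\psi,D_\psi]$ is either trivial or of order $3$ and inverted by an involution. Hence $U\cap[D_\psi,D_\psi]=[U,D_\psi]$. Therefore every $D_\psi$-invariant homomorphism $U\to k^\times$ extends to $D_\psi$. By the five-term exact sequence, inflation
\[
H^2(D_\psi/U,k^\times)\longrightarrow H^2(D_\psi,k^\times)
\]
is injective. So $o(\psi,\varphi)$ is trivial, and Theorem~\ref{thm:criterion} completes the proof.
\end{proof}

\end{document}
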